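\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbb W}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\Kc}{K_\circ}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fs}{\mathsf s}
\newcommand{\fc}{\mathsf c}
\newcommand{\ff}{\mathsf f}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Cinematic Curvature in Even Dimensions]{Sharp Estimates for Oscillatory Integral Operators with Positive Cinematic Curvature in Even Dimensions}
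\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension $n\geq6$ we determine all exponents for which oscillatory integral operators with positive cinematic curvature map $L^r$ to $L^p$ with an arbitrarily small power loss. In particular, the diagonal estimate holds for $p>2+8/(3n-2)$. This range is sharp, and it settles the diagonal problem, up to the endpoint, in the dimensions where it was open. For $n=6$ we obtain the range of the cone restriction conjecture for every phase. The main new ingredient is a two-ends incidence estimate for curved light rays that gains half a power of the width over the hairbrush bound.
\end{abstract}

\maketitle

\section{Introduction}
Let $n\geq3$, and write $x=(x',x_n)\in\R^{n-1}\times\R$ and $\xi=(\xi',\xi_{n-1})\in\R^{n-2}\times\R$. Fix a smooth amplitude $a(x;\xi)$ supported where $|x|\leq1$, $1\leq\xi_{n-1}\leq2$ and $|\xi'|\leq\xi_{n-1}$. We consider real phases $\phi$ with the following properties near $\supp a$.
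\begin{enumerate}
\item[\textbf{(H1)}] $\phi(x;\xi)$ is smooth, and homogeneous of degree $1$ in $\xi$.
\item[\textbf{(H2)}] The matrix $\partial^2_{x'\xi}\phi$ is invertible.
\item[\textbf{(H3)}] If $G(x;\xi)$ is the unit vector in the direction of $\bigwedge_{j}\partial_{\xi_j}\partial_x\phi(x;\xi)$, then $\partial^2_{\xi\xi}\langle\partial_x\phi(x;\xi),G(x;\xi_0)\rangle|_{\xi=\xi_0}$ has $n-2$ positive eigenvalues.
\end{enumerate}
For $\la\geq1$, the operator
\[
T^\la f(x):=\int e^{-2\pi i\la\phi(x/\la;\xi)}a(x/\la;\xi)f(\xi)\,d\xi
\]
is then said to have \emph{positive cinematic curvature}. Such operators are the variable coefficient versions of the extension operator for the light cone, and they include the parametrices of wave equations on Riemannian manifolds. We ask which $L^r\to L^p$ estimates hold for all of them. In even dimensions the answer is as follows.

\begin{theorem}\label{main}
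Let $n\geq6$ be even, $2\leq p\leq\infty$ and $1\leq r\leq\infty$. The estimate
\begin{equation}\label{local}
\|T^\la f\|_{L^p(B_R)}\lesssim_{\phi,a,\e}R^\e\|f\|_{L^r(\R^{n-1})},\qquad1\leq R\leq\la,
\end{equation}
holds for all operators with positive cinematic curvature, all balls $B_R$ of radius $R$ and all $\e>0$ if and only if
\begin{equation}\label{range}
p\geq2+\frac8{3n-2},\qquad \frac{6n}p+\frac4r\leq3n-2,\qquad \frac np\leq\frac{n-2}{r'}.
\end{equation}
If the three inequalities are strict, then uniformly in $\la\geq1$,
\begin{equation}\label{global}
\|T^\la f\|_{L^p(\R^n)}\lesssim_{\phi,a}\|f\|_{L^r(\R^{n-1})}.
\end{equation}
\end{theorem}

\begin{corollary}\label{diag}
For even $n\geq6$, the estimate \eqref{global} holds with $r=p$ for all $p>2+8/(3n-2)$.
\end{corollary}

Schippa \cite{S} adapted the polynomial method of \cite{GHI,OW} to these operators. He obtained the diagonal estimate for $p>4$ if $n=3$, for $p>2+8/(3n-3)$ if $n\geq5$ is odd, and for $p>2+8/(3n-4)$ if $n$ is even, and he raised the question of sharpness \cite[Remark~2.2]{S}. The cone shows that these exponents are optimal for $n\leq5$, and X.~Wang \cite{Wang} proved that they are optimal for all odd $n$. For even $n\geq6$ the interval between $2+8/(3n-2)$ and $2+8/(3n-4)$ remained open. Corollary~\ref{diag} closes it, so the diagonal threshold is now known in every dimension. Off the diagonal, \cite{Wang} gives \eqref{global} for $n\geq4$, $p>2+8/(3n-4)$ and $n/p\leq(n-2)/r'$. We do not study whether the factor $R^\e$ is needed on the boundary of the region \eqref{range}.

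For $n=6$ the conditions \eqref{range} reduce to $p\geq5/2$ and $r'\leq2p/3$. Up to the boundary, this is the range of the cone restriction conjecture in $\R^6$. That conjecture was proved in $\R^4$ by Wolff \cite{W2} and in $\R^5$ by Ou and Wang \cite{OW}. For the light cone it follows in all dimensions from the announced proof of the local smoothing conjecture \cite{OpenAI}, which we do not use. Theorem~\ref{main} shows that in $\R^6$ the Euclidean range holds for every phase. By \cite{S,Wang}, this is false for each $n\geq7$.

\subsection*{Necessary conditions}
The three conditions in \eqref{range} are known to be necessary. The first is due to Schippa \cite{S}, the second appears in \cite{Wang}, and the third comes from the Knapp example. What we prove is that there is no further obstruction.

\subsection*{Strategy of the proof}
The analytic part follows the scheme of Wang and Wu \cite{WW}, as developed for cones in \cite{GHLW,WangDensity,Wang}. It combines induction on scales, refined decoupling, and the transverse covering estimate of \cite{WangDensity}. We arrange it so that the only geometric input is a count of pairs. Let $\de=R^{-1/2}$, and take one curved light ray in each of $\de^{-(n-2)}$ separated directions. After a few short pieces of each ray have been discarded, how many rays pass transversally within distance $\de$ of a typical ray? A hairbrush argument gives the bound $\de^{-(n-1)/2}$. The sharp diagonal estimate requires $\de^{-k}$, where $k=(n-2)/2$, and this is what Theorem~\ref{incidence} provides.

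To prove it, let $X(\rho)$ be the number of transversal pairs at distance at most $\rho$. We work at the resolution $\rho$ that maximizes $\rho^{\e-k}X(\rho)$. There, the cross sections of the configuration inside null hypersurfaces have dimension less than $k$. A localized hairbrush argument shows that the sets of directions through a point have dimension at most $k$. Both properties survive a random projection to $\R^k$; here we use that $n$ is even. Over a short range of lengths the rays are straight, and a high--low argument for the projected lines bounds the product of the multiplicity and the number of points on a line. We then multiply these bounds over all ranges of lengths.

The hairbrush and two-ends arguments go back to Wolff \cite{W1,W2}, and the disjointness of hairbrushes of light rays is also used in \cite{GHLW}. The Fourier estimate for lines is a discrete form of arguments of Falconer \cite{F} and Oberlin \cite{O}, which we phrase in the high--low language of Guth, Solomon and Wang \cite{GSW}.

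\subsection*{Structure of the article}
Section~\ref{sec:nec} recalls the necessary conditions, and Section~\ref{sec:prelim} contains the analytic tools. The incidence estimate is proved in Section~\ref{sec:inc}. We deduce \eqref{local} in Section~\ref{sec:proof} and \eqref{global} in Section~\ref{sec:eps}.

\subsection*{Notation}
We put $d=n-2$ and write $x=(y,z,t)\in\R\times\R^d\times\R$, with $t=x_n$, and $\xi=s(\om,1)$, with $\om\in\R^d$. Exponents denoted by $C$ depend only on $n$. Constants implied by $\lesssim$ may also depend on $\e$, on the exponents, and on bounds for the derivatives of the phase and the amplitude. The symbols $\lessapprox$ and $\approx$ allow in addition a factor $(\log R)^{O_\e(1)}$, or $(\log\de^{-1})^{O_\e(1)}$ in Section~\ref{sec:inc}. A quantity is \emph{negligible} if it is $O_M(R^{-M})$ for every $M$.

\subsection*{Choice of parameters}
We take $\e$ small, with $1/\e$ an integer, and $R$ large. Except in Section~\ref{sec:inc}, where only some inequalities between them are needed, the parameters are
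\[
\Kc=\lceil R^{\e^6}\rceil,\qquad K=\Kc^{1/\e},\qquad K^5R^{-1/2}\leq\de\leq K^6R^{-1/2},
\]
where $1/\de$ is a power of $\Kc$.

\section{Necessary conditions}\label{sec:nec}
\begin{proposition}[\cite{S,Wang}]\label{nec}
Let $n\geq6$ be even and $p\geq2$. If \eqref{local} holds with $R=\la$ for all operators with positive cinematic curvature and all $\e>0$, then \eqref{range} holds.
\end{proposition}

The second inequality in \eqref{range} is \cite[Proposition~2.1]{Wang}. For the third, let $f_0$ be the indicator function of $\{|\om-\om_0|\leq c\la^{-1/2},\ 5/4\leq s\leq3/2\}$. For a suitable amplitude, $|T^\la f_0|\gtrsim\la^{-d/2}$ on a plank of measure $\sim\la^{n/2}$, while $\|f_0\|_r\sim\la^{-d/(2r)}$.

The first inequality is \cite[Proposition~2.1]{S} when $r=p$. We recall an example of the type found in \cite{Wi,BG}, to make clear that $r$ plays no role. Let $\phi=s(y+z\cdot\om+\frac12\langle A(t)\om,\om\rangle)$, where $A(t)$ is the direct sum of $d/2$ copies of
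\[
\begin{pmatrix}t&t^2\\t^2&t+t^3\end{pmatrix}.
\]
Since $A'(0)$ is the identity, (H1)--(H3) hold for small $t$. Put $v(\om)=(-\om_2,0,-\om_4,0,\dots)$. The curves $z=v(\om)-A(t)\om$ all satisfy $z_{2j}=tz_{2j-1}$ for $1\leq j\leq d/2$. Multiply $f_0$ by $e^{2\pi i\la v(\om_0)\cdot\xi'}$, and sum with random signs over $\sim\la^{d/2}$ points $\om_0$ near the origin that are $\la^{-1/2}$-separated. The resulting function $f$ is bounded, and all the planks lie in a set of measure $O(\la^{n-d/4})$. For some choice of signs, the integral of $|T^\la f|^2$ over this set is $\gtrsim\la$. By H\"older's inequality, \eqref{local} forces $(n-\frac d4)(\frac12-\frac1p)\geq\frac12$, which is the first inequality.

\section{Preliminaries}\label{sec:prelim}
The tools in this section are known in closely related forms \cite{BHS,GHLW,Wang}. We prove them in the normalization that we use.

\subsection{Basic reductions}
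Let $\vp_0(x;\om)=y+z\cdot\om+t|\om|^2/2$. A \emph{model phase} is a function $\vp=\vp_0+E$, where $E$ is smooth, is supported in $\{|x|+|\om|\leq3\}$, and has $C^3$ norm at most a small constant $c_n$. A \emph{model pair} $(\vp,a)$ consists of a model phase and a smooth amplitude supported in $\{|x|<1/2,\ |\om|\leq1,\ 1\leq s\leq2\}$. A family of model pairs is \emph{bounded} if each derivative of $E$ and of $a$ is bounded uniformly over the family. We set
\[
Sf(x)=S_Rf(x):=\int e^{iRs\vp(x;\om)}a(x;\xi)f(\xi)\,d\xi,\qquad dm:=R^n\,dx,
\]
and $U(x;\om):=(\vp(x;\om),\partial_\om\vp(x;\om))$. For $|\om|\leq3$, the map $x\mapsto(U(x;\om),t)$ is a small perturbation of an invertible linear map. It is therefore a bi-Lipschitz diffeomorphism of $\R^n$.

\begin{lemma}\label{normal}
Let $\vp$ be a model phase, $|\bar x|,|\bar\om|\leq3$ and $0<\sigma,\ell\leq1$. There is a symmetric matrix $H$ with eigenvalues $\sim1$ such that, in the variables defined by
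\[
U(x;\bar\om)-U(\bar x;\bar\om)=(\ell\sigma^2\tilde y,\ \ell\sigma H^{1/2}\tilde z),\quad t-\bar t=\ell\tilde t,\quad\om-\bar\om=\sigma H^{-1/2}\tilde\om,
\]
we have
\[
\vp(x;\om)-\vp(\bar x;\om)=\ell\sigma^2\bigl(\vp_0(\tilde x;\tilde\om)+\tilde E(\tilde x;\tilde\om)\bigr).
\]
Here $\tilde E$ and each of its derivatives are $O(\sigma+\ell)$ on bounded sets. For small $\sigma$ and $\ell$ the same is true of $\vp(x;\om)=\phi(x;\om,1)$ at points where \textup{(H1)--(H3)} hold, possibly after reversing the sign of $t$.
\end{lemma}
\begin{proof}
Use $(w,\zeta)=U(x;\bar\om)-U(\bar x;\bar\om)$ and $t-\bar t$ as coordinates, and let $\eta=\om-\bar\om$. By Taylor's formula the left-hand side is $w+\zeta\cdot\eta+\langle M(w,\zeta,t-\bar t;\eta)\eta,\eta\rangle$, where $M$ is smooth and symmetric and $M(0;\eta)=0$. The derivative in $t$ with $(w,\zeta)$ fixed is a derivative along the Gauss direction, so $H:=2\partial_tM(0;0)$ is positive definite. In the new variables, $\ell^{-1}M-\tilde tH/2$ and its derivatives are $O(\sigma+\ell)$.
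\end{proof}

If $\sigma$ and $\ell$ are small and the amplitude is localized smoothly to $|\tilde x|<1/2$, $|\tilde\om|\leq1$, then multiplying $\tilde E$ by a fixed cutoff gives a model pair. The pairs obtained in this way from a bounded family, or from a fixed operator $T^\la$, form a bounded family.

\subsection{A mixed-norm estimate}
For the rest of the paper $n\geq6$ is even. Fix $\frac n{2(n-3)}\leq\vartheta\leq1$, and define $h$, $p$ and $r$ by
\begin{equation}\label{edge}
h=\frac2{p-2}=\frac{3n-4+2\vartheta}4,\qquad\frac12-\frac1r=\vartheta\Bigl(\frac12-\frac1p\Bigr).
\end{equation}
These pairs $(r,p)$ form the edge $6n/p+4/r=3n-2$ of the region \eqref{range}; for $n=6$ the edge is a single point. They satisfy $2<r\leq p$ and $n/p\leq d/r'$. Following Guth \cite{G}, put
\[
\|f\|_*^2:=R^{d/2}\sup_{\om_0}\int_{|\om-\om_0|\leq R^{-1/2}}|f|^2\,d\xi .
\]
We call $\alpha>0$ \emph{admissible} if, for every bounded family of model pairs,
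\begin{equation}\label{mixed}
\|S_Rf\|_{L^p(dm)}\lesssim R^\alpha\|f\|_2^{2/r}\|f\|_*^{1-2/r}
\end{equation}
holds uniformly over the family, over $R\geq1$, and over all $f$ supported in $\{|\om|\leq1,\ 1\leq s\leq2\}$. Clearly $\alpha=n$ is admissible.

\begin{proposition}\label{reduced}
Every $\alpha>0$ is admissible.
\end{proposition}

This implies \eqref{local} in the range \eqref{range}. Indeed, let $\|f\|_r=1$. The part of $f$ where $|f|\notin[R^{-n},R^n]$ has $L^1$ norm $O(R^{-n})$ and is harmless. The rest splits into $O(\log R)$ pieces on which $|f|$ is constant up to a factor $2$, and for each of them the right-hand side of \eqref{mixed} is $O(R^\alpha)$. Hence $S_R$ maps $L^r$ to $L^p(dm)$ with norm $O(R^\e)$. By a partition of unity and Lemma~\ref{normal} with $\sigma=c$ and $\ell=cR/\la$, the operator $T^\la$ on $B_R$ is, up to changes of variables and unimodular factors, a sum of $O(1)$ model operators at scale $\sim R$. This gives \eqref{local} on the edge \eqref{edge}. The remaining pairs in \eqref{range} follow by interpolation with the $L^1\to L^\infty$ bound and by H\"older's inequality.

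\subsection{Rays}
Fix a model phase and a large constant $C_0$. The \emph{ray} with parameters $(\om,v)$, where $|\om|\leq2$ and $|v|\leq C_0$, is the curve $\ga(t)$, $-1/2\leq t<1/2$, that has last coordinate $t$ and satisfies $U(\ga(t);\om)=v$. We call $\om$ its \emph{direction}. It is an integral curve of a smooth vector field $V(x;\om)$. The function
\[
Q(x;\om,\om'):=\nabla_x\vp(x;\om')\cdot V(x;\om)
\]
vanishes to second order at $\om'=\om$, and its Hessian in $\om'$ differs from the identity by $O(c_n)$. Hence, along a ray $\ga$ with direction $\om$, and for $|\om'|\leq3$,
\begin{gather}
\tfrac d{dt}\vp(\ga(t);\om')=Q(\ga(t);\om,\om')\sim|\om-\om'|^2,\label{g1}\\
\bigl|\tfrac d{dt}\partial_\om\vp(\ga(t);\om')-(\om'-\om)\bigr|\leq\tfrac12|\om-\om'|.\label{g2}
\end{gather}
If $\ga'$ has parameters $(\om',v')$, then $D(t):=|\ga(t)-\ga'(t)|$ is comparable to $|U(\ga(t);\om')-v'|$. Therefore
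\begin{equation}\label{g3}
D(t)\lesssim D(t')+|\om-\om'||t-t'|,\qquad|\om-\om'||t-t'|\lesssim D(t)+D(t').
\end{equation}

\subsection{Wave packet decomposition}
Choose a real $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}\psi(\cdot-j)^2=1$. For $P=(\om_P,w_P,z_P)$ in $R^{-1/2}\Z^d\times R^{-1}\Z\times R^{-1/2}\Z^d$ and $1\leq s\leq2$, let
\[
g_P(\xi):=(2\pi)^{-\frac{d+1}2}R^{d/4}\,\psi\bigl(R^{1/2}(\om-\om_P)\bigr)\,e^{-iRs(w_P+z_P\cdot(\om-\om_P))}.
\]
Fourier series in the variables $(s,R^{1/2}s(\om-\om_P))$ show that the $g_P$ form a Parseval frame. Thus $f=\sum_P\langle f,g_P\rangle g_P$, and
\begin{equation}\label{frame}
\sum_P|\langle f,g_P\rangle|^2=\|f\|_2^2,\qquad\sup_{\om_0}\sum_{\om_P=\om_0}|\langle f,g_P\rangle|^2\lesssim R^{-d/2}\|f\|_*^2 .
\end{equation}
Moreover $\|\sum c_Pg_P\|_2^2\leq\sum|c_P|^2$ for all coefficients. Integration by parts in the same variables gives $|Sg_P|\lesssim_MR^{-d/4}(1+D_P)^{-M}$, where
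\[
D_P(x):=R|\vp(x;\om_P)-w_P|+R^{1/2}|\partial_\om\vp(x;\om_P)-z_P|.
\]
In particular, $\|Sg_P\|_{L^q(dm)}\lesssim1$ for $q:=2n/d$. Up to a negligible error we may discard all $P$ other than those with $|\om_P|\leq2$ and $|(w_P,z_P)|\leq C_0$. There remain $O(R^{n-1})$ indices, and each of them is the parameter of a ray $\ga_P$.

Below, $\W$ is a set of such indices, coefficients $|c_P|\leq1$ are given, and $F_\W:=\sum_{P\in\W}c_PSg_P$. For $\tau\subset\R^d$ we write $\W_\tau:=\{P\in\W:\om_P\in\tau\}$.

\subsection{Elementary estimates}
\begin{lemma}\label{flux}
We have $\int|Sg|^2\,dm\lesssim R\|g\|_2^2$. If $|\om'|\leq2$ and $|\om-\om'|\geq1/(2K)$ on $\supp g$, then for every $w$,
\[
\int_{|\vp(x;\om')-w|\leq K^4/R}|Sg|^2\,dm\lesssim K^C\|g\|_2^2 .
\]
\end{lemma}
\begin{proof}
Let $\xi_j=s_j(\om_j,1)$, $j=1,2$, belong to $\supp g$, with $|\om_j|\leq1$, and put $\Phi(x)=s_1\vp(x;\om_1)-s_2\vp(x;\om_2)$. Then $|\nabla\Phi|\sim|\xi_1-\xi_2|$, and the higher derivatives of $\Phi$ are $O(|\xi_1-\xi_2|)$. Write $\nabla\Phi=e+b\nabla_x\vp(x;\om')$, where $e$ is tangent to the level set $\Sigma$ of $\vp(\cdot;\om')$. Pairing with $V(x;\om_1)$ and using \eqref{g1}, we get $b\leq CK^2|e|$. Pairing with $V(x;\om_2)$, we get $-b\leq CK^2|e|$. Hence $|e|\gtrsim K^{-2}|\xi_1-\xi_2|$.

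By integration by parts on $\Sigma$, the kernel of the quadratic form $\int_\Sigma|Sg|^2$ is $O((1+K^{-4}R|\xi_1-\xi_2|)^{-n})$. Schur's test gives $\int_\Sigma|Sg|^2\lesssim K^CR^{1-n}\|g\|_2^2$, and we integrate over the level sets. The first estimate follows in the same way from the hyperplanes $t=\mathrm{const}$, along which the gradient of $\Phi$ is $\gtrsim|\xi_1-\xi_2|$.
\end{proof}

\subsection{Lorentz rescaling}
\begin{lemma}\label{rescale}
Let $\alpha$ be admissible and $R^{-1/10}\leq\sigma,\ell\leq1$. Suppose that the directions of $\W$ lie in a cube of side $O(\sigma)$, and that each occurs at most $J$ times. Put $\Delta=JR^{d/2}$. Then for every interval $I$ of length $\ell$,
\[
\int_{t\in I}|F_\W|^p\,dm\lesssim(R\ell\sigma^2)^{p\alpha}(\#\W)^{p/r}\Delta^{p/2-p/r}.
\]
\end{lemma}
\begin{proof}
After splitting into $O(1)$ pieces, we may suppose that $\sigma$ and $\ell$ are small and that the cube has side $c\sigma$, with $c$ small. Let $\bar\om$ be its center. Tile $\{t\in I\}$ by boxes $B$ with sides $c\ell\sigma^2,c\ell\sigma,\dots,c\ell\sigma,c\ell$ in the coordinates $(U(x;\bar\om),t)$. Let $\W_B$ consist of those $P\in\W$ for which $\{D_P\leq R^{1/10}\}$ meets $B$. This set lies within $O(R^{-2/5})$ of $\ga_P$, so by \eqref{g1} and \eqref{g2} each $P$ belongs to $O(1)$ of the $\W_B$. On $B$ we may replace $F_\W$ by $Sf_B$, where $f_B=\sum_{\W_B}c_Pg_P$. We have $\|f_B\|_2^2\leq\#\W_B$ and $\|f_B\|_*^2\lesssim\Delta$.

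Apply Lemma~\ref{normal} at the center of $B$, and let $\tilde R=R\ell\sigma^2$. On $B$ we get $|Sf_B(x)|\sim\sigma^d|\tilde S_{\tilde R}\tilde f(\tilde x)|$, where $\tilde S$ is a model operator and $|\tilde f(s(\tilde\om,1))|=|f_B(\xi)|$. Furthermore $R^ndx\sim\sigma^{-n}\tilde R^nd\tilde x$ and $\|\tilde f\|_2\sim\sigma^{-d/2}\|f_B\|_2$. Since $\sigma\tilde R^{-1/2}\geq R^{-1/2}$, the norm $\|\tilde f\|_*$ at scale $\tilde R$ is $O(\Delta^{1/2})$. Thus \eqref{mixed} gives
\[
\|Sf_B\|_{L^p(B,dm)}\lesssim\sigma^{d/r'-n/p}\tilde R^\alpha(\#\W_B)^{1/r}\Delta^{1/2-1/r}.
\]
The exponent of $\sigma$ is nonnegative. We sum the $p$th powers, using $p\geq r$.
\end{proof}

\subsection{Refined decoupling}
We use the decoupling theorem for the cone \cite[Theorem~1.2]{BD}. It states that $\|\sum_jG_j\|_q\lesssim_\e K^\e(\sum_j\|G_j\|_q^2)^{1/2}$ for $q=2n/d$, provided that the $\widehat G_j$ are supported in the $K^{-2}$-neighborhoods of boundedly overlapping sectors of aperture $O(1/K)$ of a truncated light cone. The following consequence is a version of the refined decoupling inequalities of \cite{GIOW} and \cite[Appendix~A]{GHLW}.

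\begin{lemma}\label{refdec}
Let $\mu\geq1$, and suppose that $\#\{P\in\W:D_P(x)\leq K^4\}\leq\mu$ for all $x\in Y$. Then $\int_Y|F_\W|^q\,dm\lesssim R^{C\e}\mu^{2/d}\,\#\W$.
\end{lemma}
\begin{proof}
For a lattice cube $\tau\subset\R^d$ of side $\sigma=K^{-j}$, $j\geq3$, put $F_\tau=F_{\W_\tau}$ and
\[
\mu_\tau(x):=\sigma^d+\#\{P\in\W_\tau:D_P(x)\leq2^{-j}K^4\}.
\]
Suppose that $\sigma\geq K^3R^{-1/2}$, and let $\ell=K^3/(R\sigma^2)$. Then $\sigma,\ell\leq K^{-3}$. Tile $\R^n$ by boxes $B$ with sides $\ell\sigma^2,\ell\sigma,\dots,\ell\sigma,\ell$ in the coordinates attached to the center of $\tau$. Let $\tau'$ range over the subcubes of $\tau$ of side $\sigma/K$.

In the variables of Lemma~\ref{normal}, the phase on $2B$ is $K^3s\vp_0+K^3s\tilde E$ plus a function of $\xi$. The second term has bounded derivatives. After multiplication by a bump function adapted to $2B$, the Fourier transform of $F_{\tau'}$ in the variable $K^3\tilde x$ is therefore negligible outside the $K^{-2}$-neighborhood of a sector of the cone $\{s(1,\tilde\om,|\tilde\om|^2/2)\}$. So, up to a negligible error,
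\[
\|F_\tau\|_{L^q(B)}^2\lesssim K^{2\e}\sum_{\tau'}\|F_{\tau'}\|_{L^q(2B)}^2 .
\]
For $P\in\W_\tau$ the function $D_P$ varies by $O(K^3)$ on $2B$. Hence $\sum_{\tau'}\sup_{2B}\mu_{\tau'}\leq\inf_B\mu_\tau$. Since $q/2-1=2/d$, H\"older's inequality and summation over $B$ give, up to a negligible error,
\[
\int|F_\tau|^q\mu_\tau^{-2/d}\,dm\lesssim K^{q\e}\sum_{\tau'}\int|F_{\tau'}|^q\mu_{\tau'}^{-2/d}\,dm .
\]
We iterate this until $\sigma<K^3R^{-1/2}$, with total loss $O(R^{q\e})$. At the last level, $F_\tau$ is negligible where $\mu_\tau<1$, and only $K^C$ of its terms matter at each point. The integral is then $O(K^C\#\W_\tau)$. At the first level there are $K^C$ cubes, and $\mu_\tau\leq2\mu$ on $Y$.
\end{proof}

\section{A two-ends incidence estimate}\label{sec:inc}
In this section $\Kc\geq2$ is an integer, and $K$ and $1/\de$ are powers of $\Kc$ with
\[
\de^{-\e^6}\leq\Kc\leq K\leq\de^{-\e^4}.
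\]
A \emph{scale} is an integer power of $\Kc$; there are $O_\e(1)$ scales in $[\de,1]$. For a scale $\ell\leq1$, an \emph{$\ell$-cube} is a half-open lattice cube of side $\ell$. The \emph{$\ell$-intervals} are obtained by cutting $[-1/2,1/2)$ into half-open pieces of length $\ell$. Let $\cI$ be the set of $\Kc^{-1}$-intervals.

Let $\Gamma$ be a finite family of rays of a model phase, with repetitions allowed. Two rays are \emph{transverse} if their directions lie in $K^{-1}$-cubes with disjoint closures. A \emph{shading} assigns a set $\cG(\ga)\subset\cI$ to each $\ga\in\Gamma$. A \emph{$\rho$-crossing} is a triple $(\ga,\ga',I)$ such that $\ga$ and $\ga'$ are transverse, $I\in\cG(\ga)\cap\cG(\ga')$, and $|\ga(t)-\ga'(t)|\leq\rho$ for some $t\in I$. We denote the number of $\rho$-crossings by $X(\rho)$.

\begin{theorem}\label{incidence}
Let $1\leq k\leq d$ be an integer, and let $N=\#\Gamma\leq\de^{-4n}$. Suppose that, for every $\rho\geq\de$, each ball of radius $\rho$ contains the parameters of at most $J(\rho/\de)^{2k}$ rays of $\Gamma$. Then there is a shading with $\#(\cI\setminus\cG(\ga))\lessapprox1$ for all $\ga$, such that
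\begin{align}
X(\de)&\lesssim\de^{-C\e}NJ\de^{-k},\label{inc1}\\
X(\de)&\lesssim\de^{-C\e}N(NJ/\de)^{1/2}.\label{inc2}
\end{align}
\end{theorem}

The new estimate is \eqref{inc1}; the hairbrush bound \eqref{inc2} comes out of the same proof. We may assume that $\de$ is small.

\subsection{A high--low lemma for lines}
\begin{lemma}\label{lines}
Let $W\geq3$, $A,\kappa\geq1$ and $\nu>0$, and put $\Lambda=A\log^2W$. Let $\cL$ be a finite family of lines $L(t)=a_L+tb_L$ in $\R^d$ with $|a_L|,|b_L|\lesssim W$. Let $\cP$ be a set of points $(z,t)\in\Z^d\times(W^{-1}\Z\cap[0,1])$. Assume the following for each $(z,t)\in\cP$, with a sufficiently small constant $c$.
\begin{enumerate}
\item[\textup{(i)}] There is a subfamily $\cL(z,t)$ of at least $\nu$ lines with $|L(t)-z|\lesssim1$, of which at most $Au^k$ have their slope $b_L$ in any given ball of radius $u\geq1$.
\item[\textup{(ii)}] For all $u\geq\kappa$, at most $c\Lambda^{-1}u^k\nu$ lines of $\cL$ satisfy $|L(t)-z|\leq u$.
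\end{enumerate}
Then $\nu^2\,\#\cP\lesssim\Lambda^2\kappa^{k+1}W^k\,\#\cL$.
\end{lemma}
\begin{proof}
Let $\pi$ be a random $k\times d$ matrix with independent entries, uniform in $[-1,1]$. For $v\neq0$, the vector $\pi v$ has density $O(|v|^{-k})$. Fix $(z,t)\in\cP$. By (i) and (ii), for $u\geq\kappa$ there are $O(u^k)$ points $(z',t)\in\cP$ with $|z'-z|\leq u$. Summing over dyadic distances, we see that the following bounds hold in expectation:
\begin{align}
\#\{(L,L')\in\cL(z,t)^2:|\pi(b_L-b_{L'})|\leq\sqrt k\}&\lesssim A\log W\cdot\#\cL(z,t),\label{e1}\\
\sum_{L\in\cL}\kappa^{-k}\bigl(1+|\pi(L(t)-z)|/\kappa\bigr)^{-2k}&\lesssim\frac{c\nu}{A\log W},\label{e2}\\
\#\{(z',t)\in\cP:|\pi(z'-z)|\leq1\}&\lesssim\kappa^k\log W.\label{e3}
\end{align}
By Markov's inequality we can fix $\pi$ so that all three hold, with constants ten times larger, for at least half of the points of $\cP$. Call these points good.

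Round the pairs $(\pi a_L,\pi b_L)$ to nearest lattice points. Let $\Sigma\subset\Z^k\times\Z^k$ be the resulting set, taken \emph{without} multiplicity. Choose a Schwartz function $\Psi\geq0$ on $\R^k$ that is at least $1$ on a large ball and has Fourier support in the unit ball. Put
\[
G_t(y):=\sum_{(a,b)\in\Sigma}\Psi(y-a-tb),\qquad G_t^{\rm lo}:=G_t*\kappa^{-k}\eta(\cdot/\kappa),
\]
where $\eta$ is a Schwartz function with $\widehat\eta=1$ on the unit ball. Let $(z,t)$ be good and $|y-\pi z|\leq1/2$. By \eqref{e1} and the Cauchy--Schwarz inequality, the lines of $\cL(z,t)$ give $\gtrsim\nu/(A\log W)$ different rounded slopes. Hence $G_t(y)\gtrsim\nu/(A\log W)$. By \eqref{e2}, $|G_t^{\rm lo}(y)|\leq G_t(y)/2$ if $c$ is small. Together with \eqref{e3}, this gives
\[
\nu^2\,\#\cP\lesssim\Lambda^2\kappa^k\sum_t\|G_t-G_t^{\rm lo}\|_2^2\lesssim\Lambda^2\kappa^k\int_{1/\kappa\leq|\zeta|\leq1}\sum_t\Bigl|\sum_bg_b(\zeta)e^{-itb\cdot\zeta}\Bigr|^2d\zeta,
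\]
where $g_b(\zeta)=\sum_{a:(a,b)\in\Sigma}e^{-ia\cdot\zeta}$ and $t$ runs over $W^{-1}\Z\cap[0,1]$.

Extend the sum to all $t\in W^{-1}\Z$, with a Schwartz weight that majorizes $\mathbf 1_{[0,1]}$ and has Fourier support in $[-1,1]$. By Poisson summation, the coefficient of $g_b\overline{g_{b'}}$ is $O(W)$, and it vanishes unless $(b-b')\cdot\zeta$ is within $1$ of $2\pi W\Z$. For fixed $b$ and $\zeta$, this leaves $O(\kappa W^{k-1})$ values of $b'$ with $|b'|\lesssim W$. By Schur's test and Plancherel's theorem on the torus, the integral is $\lesssim\kappa W^k\sum_b\int_{|\zeta|\leq1}|g_b|^2\lesssim\kappa W^k\,\#\Sigma$.
\end{proof}

\subsection{Normalization and incidence counts}\label{subsec:unif}
Fix a shading and a scale $\rho\in[\de,1)$ with $X(\rho)>0$. For every $\rho$-crossing $e=(\ga,\ga',I)$, choose $t_e\in I$ with $|\ga(t_e)-\ga'(t_e)|\leq\rho$. For scales $\rho\leq\rho_1\leq\ell\leq1$, the \emph{segment} $\fs_{\ell,\rho_1}(e)$ is the triple formed by
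\begin{itemize}
\item the $\ell$-interval $[t_0,t_0+\ell)$ that contains $t_e$,
\item the $(\rho_1/\ell)$-cube that contains the direction of $\ga$,
\item the $\rho_1$-cube in $\R^{n-1}$ that contains the first $n-1$ coordinates of $\ga(t_0)$.
\end{itemize}
The \emph{base point} of the segment is the center of the last cube, placed at time $t_0$. We abbreviate $\fs_\ell=\fs_{\ell,\rho}$. We define $\fs'_{\ell,\rho_1}$ and $\fs'_\ell$ in the same way from $\ga'$.

We often use two consequences of \eqref{g3}. Rays with the same segment stay within $O(\rho_1)$ of each other over its interval. Conversely, let $M\geq1$, and suppose that we know the interval, the direction up to $M\rho_1/\ell$, and the position at one time of the interval up to $M\rho_1$. Then the segment is one of $O(M^C)$ possibilities.

A \emph{label} is any tuple of the following functions of $e$: the entries $\ga$, $\ga'$, $I$; the $K^{-1}$-cubes $\tau$, $\tau'$ containing the two directions; and the segments. There are $O_\e(1)$ labels.

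\begin{lemma}\label{unif}
There is a set $\Pi$ of $\rho$-crossings with $\#\Pi\gtrapprox X(\rho)$ such that, for each label, any two nonempty fibers in $\Pi$ have the same cardinality up to a factor $\lessapprox1$.
\end{lemma}
\begin{proof}
Number the labels from $1$ to $M$. By pigeonholing there are $L\lessapprox1$, numbers $m_i$, and a set of at least $X(\rho)/L$ crossings whose fiber for the $i$th label has cardinality in $[m_i,2m_i)$, for each $i$. From this set, repeatedly delete any fiber of any label $i$ that has fewer than $m_i/(2ML)$ remaining elements. At most $X(\rho)/m_i$ fibers of the $i$th label are involved. So at most $X(\rho)/(2L)$ crossings are deleted in total.
\end{proof}

From now on labels are restricted to $\Pi$. Let $[\mathsf a]$ be the number of values of a label $\mathsf a$, and let $[\mathsf a\mid\mathsf b]:=[\mathsf a,\mathsf b]/[\mathsf b]$. By Lemma~\ref{unif}, $\mathsf a$ takes $\approx[\mathsf a\mid\mathsf b]$ values on \emph{every} fiber of $\mathsf b$. In particular,
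\[
[\mathsf a\mid\mathsf b,\mathsf d]\lessapprox[\mathsf a\mid\mathsf b],\qquad[\mathsf a\mid\mathsf d]\lessapprox[\mathsf a\mid\mathsf b]\,[\mathsf b\mid\mathsf d].
\]
Note also that $X(\rho)\lessapprox K[\ga,\ga']$. For scales $\rho\leq\ell'\leq\ell\leq1$, define
\[
\nu(\ell,\ell'):=[\fs_\ell\mid\fs_{\ell'}],\qquad\beta(\ell,\ell'):=[\fs_{\ell'}\mid\fs_\ell].
\]
Thus $\nu$ counts the long segments through a short one, and $\beta$ counts the short segments on a long one. Both are submultiplicative in the sense of $\lessapprox$, and
\begin{equation}\label{trivial}
\nu(\ell,\ell')\lesssim(\ell/\ell')^d,\qquad\beta(\ell,\ell')\lesssim\ell/\ell'.
\end{equation}
Let $\nu'$ and $\beta'$ be the corresponding quantities for $\ga'$. The ray $\ga$ determines $\fs_1$, so $[\ga,\fs_\rho]\lessapprox N\beta(1,\rho)$. Also $[\fs'_\rho\mid\fs_\rho]\lesssim1$, and $[\ga'\mid\fs_1']\lesssim J(\rho/\de)^{2k}$ by hypothesis. Combining these facts, and their analogues with the two rays exchanged, we get
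\begin{equation}\label{count}
X(\rho)\lessapprox KNJ(\rho/\de)^{2k}\min\{\beta(1,\rho)\nu'(1,\rho),\ \beta'(1,\rho)\nu(1,\rho)\}.
\end{equation}

A scale $\ell\in(\rho,1]$ is \emph{branching} if, on every fiber of $\fs_\ell$, the times $t_e$ occupy at least four $(\ell/\Kc)$-intervals. Otherwise $\fs_{\ell/\Kc}$ takes $O(1)$ values on some fiber of $\fs_\ell$, so
\begin{equation}\label{nonbranch}
\beta(\ell,\ell/\Kc)\lessapprox1\qquad\text{if $\ell$ is not branching.}
\end{equation}

\subsection{A localized hairbrush}
\begin{lemma}\label{hair}
Let $\ell$ be branching, let $\rho\leq\ell'<\ell$ be a scale, and let $W=\ell/\ell'$. Then $\nu(\ell,\ell')X(\rho)\lessapprox K^CX(C_1W\rho)$ for a constant $C_1$.
\end{lemma}
\begin{proof}
Write $\fs=\fs_\ell$, $\fc=\fs_{\ell'}$, $\ff=\fs_{\ell,W\rho}$, $\nu=\nu(\ell,\ell')$ and $\beta=\beta(\ell,\ell')$. The value of $\fs$ determines the thick segment $\ff$, and $[\ff\mid\fc]\lesssim1$.

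\emph{Step 1: disjointness.} Let $x$ be a point with last coordinate $t$. Let $\ga_1,\ga_2$ be rays, with directions $\om_1,\om_2$, that are transverse to $\ga'$. Suppose that $\ga_i$ passes within $O(\rho)$ of $x$ and of $\ga'(t_i)$, where $t+\ell/\Kc\leq t_1\leq t_2$. By \eqref{g1}, the function $\vp(\cdot;\om_2)$ is constant along $\ga_2$ and nondecreasing along $\ga_1$. Therefore
\[
\vp(\ga'(t_2);\om_2)\leq\vp(x;\om_2)+O(\rho)\leq\vp(\ga'(t_1);\om_2)+O(\rho).
\]
Along $\ga'$ this function increases at a rate $\gtrsim K^{-2}$, so $t_2-t_1\lesssim K^2\rho$. Then \eqref{g3} gives $|\om_1-\om_2|\lesssim K^3\rho/\ell$. The same conclusion holds if $t_1,t_2\leq t-\ell/\Kc$.

\emph{Step 2: counting inside a thick segment.} Fix a value of $(\ff,\ga')$. For each value of $\fs$ on this fiber, choose a crossing $e$ of the fiber with that value. Since $\ell$ is branching, the full fiber of $\fs$ contains a value of $\fs_{\ell/\Kc}$ whose interval is at distance at least $\ell/\Kc$ from $t_e$. Together with these two values there occur $\approx[\fc\mid\fs,\fs_{\ell/\Kc}]\gtrsim\beta/\Kc$ values of $\fc$. By Step~1, applied at the base point of $\fc$, each value of $\fc$ is obtained in this way from $O(K^C)$ values of $\fs$. Hence
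\[
\beta\,[\fs\mid\ff,\ga']\lessapprox K^C[\fc\mid\ff]\lesssim K^C\frac{[\fc]}{[\ff]}=K^C\frac\beta\nu\,[\fs\mid\ff].
\]
Multiply by $(\nu/\beta)[\ff,\ga'][\ga\mid\fs]$. Since $[\fs,\ga'][\ga\mid\fs]\gtrapprox[\ga,\ga']$ and $[\ga,\fs]=[\ga,\ff]$, we obtain
\begin{equation}\label{hair1}
\nu X(\rho)\lessapprox K^C[\ff,\ga']\,[\ga\mid\ff].
\end{equation}

\emph{Step 3: coarse crossings.} For each value of $(\ff,\ga')$, choose a crossing $e$ with that value, and let $I$ and $\tau$ be its labels. There are $\gtrapprox K^{-C}[\ga\mid\ff]$ rays $\ga''$ that occur as first entry on the fiber of $(\ff,I,\tau)$. Each is transverse to $\ga'$, has $I\in\cG(\ga'')$, and is within $O(W\rho)$ of $\ga'$ at time $t_e$. So $(\ga'',\ga',I)$ is a $C_1W\rho$-crossing. By \eqref{g3}, the pair $(\ga'',\ga')$ determines $t_e$ up to $O(KW\rho)=O(K\ell)$, and hence $\ff$ up to $O(K)$ choices. The right-hand side of \eqref{hair1} is therefore $\lessapprox K^CX(C_1W\rho)$.
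\end{proof}

\subsection{The extremal resolution}
In this subsection we assume that $\rho$ maximizes $\rho^{\e-k}X(\rho)$ among all scales in $[\de,\infty)$. Then
\begin{equation}\label{max}
X(u\rho)\leq K^ku^{k-\e}X(\rho)\qquad\text{for all }u\geq1,
\end{equation}
and Lemma~\ref{hair} gives
\begin{equation}\label{dirs}
\nu(\ell,\ell')\lessapprox K^C(\ell/\ell')^k\qquad\text{if $\ell$ is branching.}
\end{equation}
Over a short range of scales we can insert the factor $\beta$ on the left. Put
\[
\Theta(\ell,\ell'):=\nu(\ell,\ell')\beta(\ell,\ell')(\ell'/\ell)^k .
\]

\begin{lemma}\label{window}
Let $\ell\leq\de^\e$ be branching. Let $\ell'\leq\ell$ be a scale with $\ell'\geq\de^\e\ell$ and $\ell'\geq\de^{-\e}\rho$. Then $\Theta(\ell,\ell')\lessapprox\de^{-C\e^2}$.
\end{lemma}
\begin{proof}
We may assume $\ell'<\ell$, and we use the notation $\fs,\fc,\nu,\beta,W$ of Lemma~\ref{hair}. Let $\sigma=\rho/\ell'$. The hypotheses give
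\begin{equation}\label{small}
\ell\sigma=W\rho,\qquad\sigma,\ell\leq\de^\e\leq\min\{1/W,K^{-2}\}.
\end{equation}

\emph{Step 1: straightening.} Consider a value of $\fc$, with base point $x_\fc$ at time $t_\fc$. Let $\bar\om$ be the center of its $\sigma$-cube of directions, and put $(w(x),z(x))=U(x;\bar\om)$. The \emph{box} of $\fc$ consists of the $\ell$-interval $[t_0,t_0+\ell)$ containing $t_\fc$, the $\sigma$-cube, the $\rho$-cube in $\R$ containing $w(x_\fc)$, and the $W\rho$-cube containing $z(x_\fc)$. Denote the centers of the last two cubes by $\bar w$ and $\bar z$.

For a box $B$, let $\cP_B$ be the set of values of $\fc$ with this box. Let $\cL_B$ be the set of values of $\fs$ that occur together with an element of $\cP_B$. By \eqref{g1}, \eqref{g2} and \eqref{small}, every ray $\ga$ with segment in $\cL_B$ satisfies
\begin{equation}\label{inbox}
w(\ga(t))=\bar w+O(\rho),\qquad z(\ga(t))=\bar z+O(W\rho)\qquad(t_0\leq t<t_0+\ell).
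\end{equation}
So each value of $\fs$ belongs to $O(1)$ of the sets $\cL_B$.

The points in \eqref{inbox} lie within $O(\ell)$ of a fixed point $\bar x$. Let $H$ be the Hessian of $Q(\bar x;\bar\om,\cdot)$ at $\bar\om$; it is close to the identity. If $\ga$ has direction $\om$, then $\frac d{dt}z(\ga(t))=H(\bar\om-\om)+O(\sigma(\sigma+\ell))$. By \eqref{small}, for $0\leq t<1$ we get
\[
\frac{z(\ga(t_0+\ell t))-\bar z}\rho=a+tb+O(1),\qquad b=\frac\ell\rho H(\bar\om-\om),\qquad|a|,|b|\lesssim W.
\]
Choosing one ray for each segment, we may regard $\cL_B$ as a family of lines. To $\fc\in\cP_B$ we attach the point $((z(x_\fc)-\bar z)/\rho,(t_\fc-t_0)/\ell)$, with the first component rounded to $\Z^d$. This map is $O(1)$-to-one.

\emph{Step 2: hypothesis \textup{(i)} of Lemma~\ref{lines}.} The $\approx\nu$ segments that occur with $\fc$ give lines that pass within $O(1)$ of its point. Let $1\leq u\leq W$ be a scale, and consider those whose slopes lie in a ball of radius $u$. Their directions lie in a ball of radius $O(u\rho/\ell)$, and they pass within $O(\rho)$ of $x_\fc$. So $\fs_{\ell/u}$ takes $O(1)$ values on the corresponding crossings in the fiber of $\fc$. By \eqref{dirs}, there are $\lessapprox\nu(\ell,\ell/u)\lessapprox K^Cu^k$ such segments. Thus (i) holds with $A\lessapprox K^C$.

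\emph{Step 3: hypothesis \textup{(ii)}.} For $u\geq1$ and $\fc\in\cP_B$, let $M_u(\fc)$ be the number of lines of $\cL_B$ that are within $u$ of the point of $\fc$ at its time. Consider the triples $(\fc,\ga',\ga'')$ such that $(\fc,\ga')$ is attained by some $e=(\ga,\ga',I)\in\Pi$, and $\ga''$ occurs as first entry on the fiber of a segment counted by $M_u(\fc)$. The number of these triples is
\[
\gtrapprox[\ga'\mid\fc]\,[\ga\mid\fs]\sum_\fc M_u(\fc).
\]
For each triple, $(\ga'',\ga',I)$ is an $O(u\rho)$-crossing. Indeed, $\ga''$ has a crossing in the $\ell$-interval of $B$, which is contained in $I$; hence $I\in\cG(\ga'')$. The directions of $\ga''$ and $\ga$ lie in the same $\sigma$-cube, so $\ga''$ is transverse to $\ga'$. Finally, $\ga''$ is within $O(u\rho)$ of $\ga$ at time $t_\fc$, and by \eqref{g3} also at time $t_e$.

Conversely, $\ga''$ determines $\bar\om$. The function $w(\ga'(t))-w(\ga''(t))$ has derivative $\gtrsim K^{-2}$ by \eqref{g1} and \eqref{small}, and it is $O(\rho)$ at $t_e$ by \eqref{inbox}. So $(\ga'',\ga')$ determines $t_e$ and $\ga(t_e)$ up to $O(K^2\rho)$, and hence $\fc$ up to $O(K^C)$ choices. By \eqref{max}, the number of triples is therefore
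\[
\lesssim K^Cu^{k-\e}X(\rho)\lessapprox K^Cu^{k-\e}\,[\fc]\,[\ga'\mid\fc]\,\nu\,[\ga\mid\fs].
\]
It follows that the average of $M_u(\fc)$ over all values of $\fc$ is $\lessapprox K^Cu^{k-\e}\nu$.

Let $\kappa=\de^{-\e^2}$, and apply Markov's inequality for the $O(\log\de^{-1})$ relevant dyadic values of $u$. For at least half of the values of $\fc$ we obtain
\[
M_u(\fc)\lessapprox K^C\de^{\e^3}u^k\nu\qquad\text{for all }u\geq\kappa.
\]
Since $K\leq\de^{-\e^4}$, these values satisfy (ii) when $\e$ and $\de$ are small.

\emph{Step 4: summation.} Apply Lemma~\ref{lines} in each box, to the points that satisfy (ii), and sum over the boxes. This gives $\nu^2[\fc]\lessapprox\kappa^CW^k[\fs]$. Since $\nu[\fc]=\beta[\fs]$, the lemma follows.
\end{proof}

\begin{lemma}\label{chain}
If the scale $1$ is branching, then $\nu(1,\rho)\beta(1,\rho)\lessapprox\de^{-C\e}\rho^{-k}$.
\end{lemma}
\begin{proof}
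Let $\ell_0=1$. Given a branching scale $\ell_i$, let $\ell_i^*$ be the smallest branching scale in $[\de^\e\ell_i,\ell_i]$. Let $\ell_{i+1}$ be the largest branching scale below $\ell_i^*$. If there is none, put $\ell_{i+1}=\rho$ and stop. Except at the last step we have $\ell_{i+1}<\de^\e\ell_i$, so there are at most $1/\e+1$ steps.

No scale strictly between $\ell_{i+1}$ and $\ell_i^*$ is branching. Hence $\beta(\ell_i^*,\ell_{i+1})\lessapprox\Kc$ by \eqref{trivial} and \eqref{nonbranch}, and $\Theta(\ell_i^*,\ell_{i+1})\lessapprox K^C$ by \eqref{dirs}. Lemma~\ref{window} gives $\Theta(\ell_i,\ell_i^*)\lessapprox\de^{-C\e^2}$, unless $i=0$ or $\ell_i^*<\de^{-\e}\rho$. There are at most three such exceptional indices, and for them \eqref{trivial} gives $\Theta(\ell_i,\ell_i^*)\lesssim\de^{-C\e}$. Multiplying all these bounds, we get $\Theta(1,\rho)\lessapprox\de^{-C\e}$.
\end{proof}

\subsection{Proof of Theorem~\ref{incidence}}
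Call $\Pi$ \emph{two-ended} if the scale $1$ is branching both for $\Pi$ and for the set obtained by exchanging $\ga$ and $\ga'$. We claim that if a shading violates \eqref{inc1} or \eqref{inc2}, with suitably large constants, then for some scale $\rho\in[\de,1)$ the set $\Pi$ of Lemma~\ref{unif} is not two-ended.

For \eqref{inc2}, take $\rho=\de$. If $\Pi$ is two-ended, Lemma~\ref{hair} gives $\nu(1,\de)X(\de)\lessapprox K^CN^2$. By \eqref{count} and \eqref{trivial}, $X(\de)\lessapprox KNJ\de^{-1}\nu(1,\de)$. The product of these two inequalities gives \eqref{inc2}.

For \eqref{inc1}, let $\rho\geq\de$ be a scale that maximizes $\rho^{\e-k}X(\rho)$. It exists because $X\leq KN^2$. If $\rho\geq1$, then $X(\de)\leq\de^{k-\e}KN^2$, and \eqref{inc1} holds because $N\lesssim J\de^{-2k}$. Suppose that $\rho<1$ and that $\Pi$ is two-ended. We bound the minimum in \eqref{count} by the geometric mean, and we apply Lemma~\ref{chain} to both rays. The result is
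\[
X(\de)\leq(\de/\rho)^{k-\e}X(\rho)\lessapprox\de^{-C\e}(\de/\rho)^kNJ(\rho/\de)^{2k}\rho^{-k}=\de^{-C\e}NJ\de^{-k}.
\]
This proves the claim.

Now start from the shading $\cG(\ga)=\cI$. As long as one of the two estimates fails, take $\rho$ and $\Pi$ as in the claim. By symmetry we may suppose that $1$ is not branching for $\Pi$. By \eqref{nonbranch}, each ray $\ga$ then occurs as first entry in $\Pi$ together with $\lessapprox1$ intervals $I$. Remove these intervals from $\cG(\ga)$. This destroys every crossing in $\Pi$, and thus a proportion $\gtrapprox1$ of all $\rho$-crossings. It creates no crossing at any scale. There are $O_\e(1)$ scales in $[\de,1)$, and initially $X\leq\de^{-C}$. So the procedure stops after $\lessapprox1$ steps, and the final shading has the required properties. \qed

\section{Completion of the proof}\label{sec:proof}
We prove Proposition~\ref{reduced}. Let $\alpha$ be admissible, and let $\e\leq\alpha$ be small. We shall show that
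\begin{equation}\label{improve}
\max\{(1-\e^6/2)\alpha,\ C\e\}\quad\text{is admissible.}
\end{equation}
This suffices. If the infimum $\alpha_*$ of the admissible exponents were positive, we could fix a small $\e<\alpha_*/C$ and then take $\alpha$ close to $\alpha_*$, which would give a contradiction.

Decompose $f$ into wave packets, and discard the coefficients smaller than $R^{-10n}\|f\|_2$. The others fall into $O(\log R)$ dyadic classes. After normalization it is enough to consider $F_\W$ with $|c_P|\sim1$. Let $N=\#\W$, let $J$ be the largest number of elements of $\W$ with the same direction, and put $\Delta=JR^{d/2}$. By \eqref{frame}, $N\lesssim\|f\|_2^2$ and $\Delta\lesssim\|f\|_*^2$. So we have to compare $\int|F_\W|^p\,dm$ with
\[
\mathcal M:=N^{p/r}\Delta^{p/2-p/r}=N\bigl(N^{1-\vartheta}\Delta^\vartheta\bigr)^{1/h}.
\]

For $\rho\geq\de$, a ball of radius $\rho$ contains the directions of at most $K^CJ(\rho/\de)^d$ elements of $\W$. Hence Theorem~\ref{incidence} applies to the rays $\ga_P$, with $k=d/2$ and with $K^CJ$ in place of $J$. It provides a shading such that
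\[
X(\de)\lesssim R^{C\e}N\min\bigl\{\Delta R^{-d/4},\ (N\Delta)^{1/2}R^{(1-d)/4}\bigr\}.
\]
Take the geometric mean with weights $2\vartheta-1$ and $2-2\vartheta$. Since $h-\frac n2=\frac d4-\frac{1-\vartheta}2$, we obtain
\begin{equation}\label{pairs}
X(\de)\lesssim R^{C\e}\mathcal X,\qquad\mathcal X:=N^{2-\vartheta}\Delta^\vartheta R^{n/2-h}.
\end{equation}
For $I\in\cI$, let $\W^I:=\{P\in\W:I\in\cG(\ga_P)\}$. On the slab $\{t\in I\}$ we write $F_\W=F_{\W\setminus\W^I}+F_{\W^I}$.

\subsection{The one-end part}
We have $\sum_I\#(\W\setminus\W^I)\lessapprox N$ and $p\geq r$. Lemma~\ref{rescale} with $\sigma=1$ and $\ell=1/\Kc$ therefore gives
\begin{equation}\label{oneend}
\sum_I\int_{t\in I}|F_{\W\setminus\W^I}|^p\,dm\lessapprox(R/\Kc)^{p\alpha}\mathcal M.
\end{equation}

\subsection{The two-ends part: reduction to a broad estimate}
Fix $I$, and write $F_\tau=F_{\W^I_\tau}$ for the $K^{-1}$-cubes $\tau$. At every point,
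\[
|F_{\W^I}|\lesssim\max_\tau|F_\tau|+K^d\max_{\tau,\tau'}|F_\tau F_{\tau'}|^{1/2},
\]
where the second maximum is over cubes with disjoint closures. To see this, take the largest term and separate the cubes adjacent to it from the others. By Lemma~\ref{rescale} with $\sigma=1/K$ and $\ell=1$, the first maximum contributes, after summation over $I$,
\begin{equation}\label{narrow}
\lesssim\Kc(R/K^2)^{p\alpha}\mathcal M\leq(R/\Kc)^{p\alpha}\mathcal M.
\end{equation}
Here we used $\Kc=K^\e$ and $\e\leq\alpha$. There are $K^C$ choices of $(I,\tau,\tau')$, so it remains to prove
\begin{equation}\label{broad}
\int_{t\in I}|F_\tau F_{\tau'}|^{p/2}\,dm\lesssim R^{C\e}\mathcal M.
\end{equation}

\subsection{The two-ends part: the broad estimate}
For dyadic $\mu_1,\mu_2\geq1$, let $Y$ be the set of points with $t\in I$ at which $D_P\leq K^4$ for $\sim\mu_1$ elements of $\W^I_\tau$ and for $\sim\mu_2$ elements of $\W^I_{\tau'}$. Outside these $O(\log^2R)$ sets the integrand in \eqref{broad} is negligible. Put $\mu=(\mu_1\mu_2)^{1/2}$ and $G=|F_\tau F_{\tau'}|^{1/2}$.

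We use the transverse covering argument of \cite{WangDensity}. The planks $\{D_{P'}\leq K^4,\ t\in I\}$ with $P'\in\W^I_{\tau'}$ cover $Y$ about $\mu_2$ times. On one such plank, the term of $F_\tau$ with index $P$ is negligible unless $D_P\leq K^4$ somewhere on the plank. In that case $\ga_P$ and $\ga_{P'}$ are within $O(K^4R^{-1/2})$ of each other at a time in $I$, so $(\ga_P,\ga_{P'},I)$ is a $\de$-crossing. Applying Lemma~\ref{flux} to the sum of these terms, summing over $P'$, and using \eqref{pairs}, we get
\[
\mu_2\int_Y|F_\tau|^2\,dm\lesssim R^{C\e}\mathcal X.
\]
The same holds with $(\mu_1,\tau')$ in place of $(\mu_2,\tau)$. We combine these bounds by the Cauchy--Schwarz inequality, and we do the same with the first estimate of Lemma~\ref{flux} and with Lemma~\ref{refdec}. This yields
\[
\int_YG^2\,dm\lesssim R^{C\e}\min\{\mathcal X/\mu,\ RN\},\qquad\int_YG^q\,dm\lesssim R^{C\e}\mu^{2/d}N.
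\]
We have $p=2(1-\theta)+q\theta$ for $\theta=d/(2h)$. Moreover $1-\theta=\frac1h+\frac{h-n/2}h$, and $h\geq n/2$. By H\"older's inequality,
\begin{align*}
\int_YG^p\,dm&\lesssim R^{C\e}\Bigl(\frac{\mathcal X}\mu\Bigr)^{1/h}(RN)^{(h-n/2)/h}\bigl(\mu^{2/d}N\bigr)^{d/(2h)}\\
&=R^{C\e}N\Bigl(\frac{R^{h-n/2}\mathcal X}N\Bigr)^{1/h}=R^{C\e}\mathcal M.
\end{align*}
This proves \eqref{broad}. The estimates \eqref{oneend}, \eqref{narrow} and \eqref{broad} give \eqref{improve}, and Proposition~\ref{reduced} follows. Together with Proposition~\ref{nec}, this proves the first assertion of Theorem~\ref{main}.

\section{Removal of the \texorpdfstring{$\e$}{epsilon}-loss}\label{sec:eps}
We use the following version of the $\e$-removal lemmas of Tao \cite{T} and of Guth, Hickman and Iliopoulou \cite{GHI}.

\begin{proposition}[{\cite[Section~6]{Wang}}]
Let $T^\la$ have positive cinematic curvature, and let $2\leq r\leq p_0$. If \eqref{local} holds for all $\e>0$ and all $p\geq p_0$, then \eqref{global} holds for all $p>p_0$.
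\end{proposition}

Every pair $(r,p_0)$ on the edge \eqref{edge} satisfies these hypotheses, so \eqref{global} holds for this $r$ and all $p>p_0$. Interpolation with the $L^1\to L^\infty$ bound and H\"older's inequality give \eqref{global} whenever the three inequalities in \eqref{range} are strict. This completes the proof of Theorem~\ref{main}. When $r=p$, the second inequality in \eqref{range} coincides with the first, and the third follows from the first because $n\geq6$. This proves Corollary~\ref{diag}.

\end{document}
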